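\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,fullpage}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbf C}\newcommand{\R}{\mathbf R}\newcommand{\Q}{\mathbf Q}
\newcommand{\Z}{\mathbf Z}\newcommand{\A}{\mathbf A}\newcommand{\HH}{\mathbb H}
\newcommand{\fo}{\mathfrak o}\newcommand{\fc}{\mathfrak c}\newcommand{\fd}{\mathfrak d}
\newcommand{\ff}{\mathfrak f}\newcommand{\cA}{\mathcal A}\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}\newcommand{\bL}{\mathbf L}\newcommand{\eps}{\varepsilon}
\newcommand{\mm}{\mathsf m}
\DeclareMathOperator{\GL}{GL}\DeclareMathOperator{\SL}{SL}\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\OO}{O}\DeclareMathOperator{\Sp}{Sp}\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\vol}{vol}\DeclareMathOperator{\Ind}{Ind}\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}\DeclareMathOperator{\real}{Re}\DeclareMathOperator{\Nm}{N}
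\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem*{question}{Question}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem*{rems}{Remarks}

\begin{document}
\title{The Weyl law for cusp forms of orthogonal type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every number field and every $N\geq3$, we show that the number of cuspidal automorphic representations of $\GL_N$ of orthogonal type with analytic conductor at most $X$ is asymptotic to $CX^{(N+1)/2}$, where $C$ is a product of local masses. For odd $N$ this counts all self-dual cusp forms. For even $N$ the family is spread over infinitely many orthogonal groups, each of which contributes density zero. The result is an analogue in every rank of the Gauss--Siegel mean value theorem for class numbers.
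\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Motivation and statement of results}
Sarnak, Shin and Templier \cite{SST} proposed measuring a family of automorphic representations by the number of its members of bounded analytic conductor. Petrow \cite{Pe} carried this out for the characters of a torus. Brumley and Mili\'cevi\'c \cite{BM} did so for $\GL_1$ and $\GL_2$, and for $\GL_N$ with a sphericity condition at infinity. In these works the group is fixed. Some of the oldest families, however, are defined by a symmetry of the $L$-function and do not belong to one connected group. The basic instance is the following.

\begin{question}
How many cuspidal automorphic representations of $\GL_N$ over a number field $k$ are of orthogonal type?
\end{question}

A unitary cuspidal representation $\Pi$ is \emph{of orthogonal type} if its partial symmetric square $L$-function has a pole at $s=1$. For odd $N$ this just says that $\Pi$ is self-dual. For $N=1$ the Question asks for the number of quadratic fields. For $N=2$ it is essentially Gauss's problem on the mean value of class numbers, settled by Lipschitz and Siegel \cite{Si}.

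In higher rank, self-dual representations have been counted at fixed level by Kala \cite{Ka} and in the weight aspect by Dalal and Gerbelli-Gauthier \cite{DG}. Takanashi and Wakatsuki \cite{TW} treat twisted traces along principal congruence subgroups. We answer the Question for all $N\geq3$, with no restriction at any place.

Let $\cA_N$ be the set of $\Pi$ of orthogonal type. Each has a central character $\chi_\Pi$ with $\chi_\Pi^2=1$, and local parameters $\phi_v$ with values in $\OO_N(\C)$. At a finite place put $\fc_v(\phi)=q_v^{c(\phi)}$, where $c$ is the Artin exponent. At an infinite place write $L(s,\phi)=\prod_i\Gamma_{F_i}(s+\kappa_i)$ and put $\fc_v(\phi)=\prod_i(1+|\kappa_i|)^{[F_i:\R]}$. Up to a constant, $\fc(\Pi)=\prod_v\fc_v(\phi_v)$ is the analytic conductor used in \cite{Pe}. Throughout,
\[
a=\frac{N+1}2,\qquad r=\lceil N/2\rceil,\qquad n=\lfloor N/2\rfloor .
\]

Let $\Phi_v$ be the space of tempered $N$-dimensional orthogonal parameters over $k_v$. In \eqref{nu} we define a measure $\nu_v$ on $\Phi_v$. It is the Plancherel measure of the corresponding classical groups divided by the size of the $L$-packet. The \emph{local mass} is
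\[
\mm_v=\frac12\int_{\Phi_v}\fc_v(\phi)^{-a}\,d\nu_v(\phi).
\]

\begin{theorem}\label{MT1}
Let $k$ be a number field and $N\geq3$. As $X\to\infty$,
\[
\#\{\Pi\in\cA_N:\fc(\Pi)\leq X\}\sim C\,X^{(N+1)/2},\qquad
C=\frac{\zeta_k^*}{a}\prod_{v\mid\infty}\mm_v\prod_{v\nmid\infty}(1-q_v^{-1})\mm_v ,
\]
where $\zeta_k^*$ is the residue of $\zeta_k$ at $1$. The masses are finite and the product converges absolutely to a positive number.
\end{theorem}

Behind this lies a class number formula for individual central characters. Fix a non-trivial character of $\A/k$. Let $S_0$ consist of the infinite places, the places above $2$, and the places where this character has conductor different from $\fo_v$. For a finite set $S\supseteq S_0$ and a quadratic character $\chi$, let $D^S_\chi$ be the norm of the prime-to-$S$ part of its conductor, and put
\begin{equation}\label{w}
w^S(\chi)=(D^S_\chi)^{(N-1)/2}\,\zeta_k^S(2)\zeta_k^S(4)\cdots\zeta_k^S(2r-2)\times
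\begin{cases}L^S(r,\chi)&N\text{ even},\\ 1&N\text{ odd}.\end{cases}
\end{equation}
A subset of $\Phi_S=\prod_{v\in S}\Phi_v$ is a \emph{Jordan set} if it is relatively compact and its boundary is null for $\nu_S=\prod_{v\in S}\nu_v$.

\begin{theorem}\label{MT2}
Let $\cB\subset\Phi_S$ be a Jordan set of parameters with a common determinant $\delta$. Let $h(\chi,\cB)$ be the number of $\Pi\in\cA_N$ with $\chi_\Pi=\chi$, $\phi_S\in\cB$, and $c(\phi_v)=c(\chi_v)$ for all $v\notin S$. Then
\[
\sum_{\chi_S=\delta,\ D^S_\chi\leq Z}\big|h(\chi,\cB)-\nu_S(\cB)\,w^S(\chi)\big|=o(Z^{a}).
\]
In particular $h(\chi,\cB)/w^S(\chi)\to\nu_S(\cB)$ along a set of such $\chi$ of density one.
\end{theorem}

\begin{corollary}\label{cor}
Order $\cA_N$ by analytic conductor.
\begin{enumerate}
\item For a Jordan set $\cB\subset\Phi_S$, the $\Pi$ with $\phi_S\in\cB$ have density $\int_\cB\prod_{v\in S}(2\mm_v)^{-1}\fc_v^{-a}\,d\nu_v$. In particular, those that are tempered at a given place have density one.
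\item The number of $\Pi$ with $\fc(\Pi)\leq X$ and a given central character is $O_\eps(X^{N/2+\eps})$.
\end{enumerate}
\end{corollary}

\begin{rems}
\begin{enumerate}
\item For even $N$, the central character determines the quasi-split form of $\SO_N$ from which $\Pi$ is transferred. By Corollary \ref{cor}(2), Weyl laws for individual groups see none of the main term. We need estimates that are uniform in the group.
\item We use Arthur's classification \cite{Ar2} for quasi-split groups. The results that it left pending are supplied by \cite{AGIKMS} and \cite{HD}.
\item We obtain no rate of convergence. Our geometric estimates save a power of the conductor, but the removal of the continuous spectrum and the approximation of sharp cutoffs are qualitative.
\end{enumerate}
\end{rems}

\subsection{Examples}
\begin{example}
The self-dual cusp forms on $\GL_3$ are the quadratic twists of adjoint lifts of non-dihedral forms on $\GL_2$ \cite{Ra}. By Theorem \ref{MT1}, there are $\sim CX^2$ of them with conductor at most $X$.
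\end{example}

\begin{example}
Let $N=4$ and $k=\Q$, and let $\chi$ correspond to the quadratic field $E$ of discriminant $D$. Apart from factors at $S$, the weight \eqref{w} is $|D|^{3/2}\zeta_E(2)$, which is proportional to the covolume of $\SL_2(\fo_E)$. This is as expected, since Asai lifts of Hilbert and Bianchi forms of level one have conductor $|D|$. Summing over $D$ gives $X^{5/2}$.
\end{example}

\subsection{Relation to the Malle conjecture}
The following heuristic is not used in the proofs. Suppose that one counts global parameters with values in a compact Lie group. A type of ramification with conductor exponent $c$ and local measure about $q^m$ adds $q^{m-cs}$ to each Euler factor of the counting series. This suggests the growth exponent $\max(m+1)/c$.

For a finite group $m=0$, and this is Malle's exponent \cite{Ma}. For a torus it is the exponent $\max(\dim D(S)+1)/|S|$ of \cite{Pe}. For $\OO(N)$, inertia acting through a reflection has $c=1$ and $m=(N-1)/2$. Thus Theorem \ref{MT1} may be read as Malle's conjecture for $\OO(N)$, with reflections in the role that transpositions play for the symmetric group.

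\subsection{Outline of the proof}
\begin{enumerate}
\item In section \ref{nonarch} we identify the conductor with the least discriminant of a quadratic lattice whose group fixes a vector. The key point is that a doubling integral is invertible at the least level.
\item In section \ref{arch} we construct archimedean test functions whose support and norm are controlled uniformly in the $K$-type.
\item In section \ref{geom} we sum the automorphic kernel over all groups and levels at once. This becomes a lattice point problem for quadratic forms, with a saving of the square root of the conductor.
\item In sections \ref{traceineq} and \ref{planch} we deduce a Plancherel law for the cuspidal spectrum.
\item In section \ref{final} we discard the non-simple Arthur parameters and assemble the count.
\end{enumerate}

\subsection{Index of notation}
\begin{center}
\begin{tabular}{|l|l|l|}\hline
Notation&Definition&Location\\\hline\hline
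$R$, $|R|$&a quadratic order, the norm of its discriminant&\S\ref{groups}\\
$V$, $L_R$, $K(L)$&quadratic space, lattice, discriminant kernel&\S\ref{groups}\\
$G$, $e_R$, $e_\chi$&classical group, test functions&\S\ref{groups}\\
$P_\phi$, $\nu_v$&$L$-packet, measure on parameters&\S\ref{arthur}\\
$\|g\|_L$, $Z_L(s)$&doubling kernel and integral&\S\ref{doubling}\\
$\lambda(\pi)$, $\beta(\lambda)$&infinitesimal character, Plancherel majorant&\S\ref{arch}\\
$L_x$, $\lambda_i$&lattice of an adelic point, its successive minima&\S\ref{global}\\\hline
\end{tabular}
\end{center}

\section{Background and notation}
Implied constants may depend on $k$, $N$ and $\eps$. The trivial character counts as quadratic.

\subsection{Groups, lattices and test functions}\label{groups}
We work over $k$ or over a completion. A quadratic character $\chi$ determines an \'etale quadratic algebra $E$. Its orders are the rings $R=\fo+\ff\fo_E$, of discriminant $\fd_R=\fd_\chi\ff^2$. Write $|R|=\Nm\fd_R$. With $\HH$ the hyperbolic plane and with the norm form on $E$, put
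\[
L_R=\HH^{r-1}\oplus R\ \subset\ V=\HH^{r-1}\oplus E .
\]
Dual lattices are taken for the bilinear form $Q(x+y)-Q(x)-Q(y)$, where $Q$ is the quadratic form. The module $L_R^*/L_R$ has order $|R|$. It is cyclic at odd places, and has a cyclic submodule of bounded index at the others. For an integral quadratic lattice $L$ over $\fo_v$, let $K(L)$ be the group of isometries $g$ with $(g-1)L^*\subseteq L$.

At a finite place, let $\omega^{(j)}$ be the Weil representation of $\Sp_{2j}\times\OO(V)$ on Schwartz functions on $V^j$, for an additive character of conductor $\fo_v$. The functions on $(L_R^*/L_R)^j$ form a subspace $\rho_R^{(j)}$. It is stable under $\Sp_{2j}(\fo_v)$, and is fixed pointwise by $K(L_R)$ and by the principal congruence subgroup of level $\fd_R$. Define
\[
(G,K_R,\rho_R)=\begin{cases}(\SO(V),\ K(L_R)\cap\SO(V),\ 1)&N\text{ even},\\
(\Sp_{2n},\ \Sp_{2n}(\fo_v),\ \rho_R^{(n)})&N\text{ odd}.\end{cases}
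\]
Let $e_R=\tr\rho_R/\vol(K_R)$, extended by zero, so that $\tr\pi(e_R)=\dim(\pi\otimes\rho_R)^{K_R}$. It has a self-adjoint convolution square root $e_R^{1/2}$ of the same level, supported in $K_R$. We write $e_\chi$ when $R=\fo_E$. Globally, $e_R^S$ is the product of these functions over the places outside $S$.

For odd $N$, the Heisenberg operators form a basis of $\End(\rho_R)$ indexed by $(L_R^*/L_R)^{2n}$, which $K_R$ permutes up to scalars of modulus one. Hence
\begin{equation}\label{char}
|\tr\rho_R(g)|^2\leq\#\{x\in(L_R^*/L_R)^{2n}:gx=x\}.
\end{equation}

Give $G(k_v)$ the Haar measure coming from the self-dual measure on its Lie algebra, for the form $\frac12\tr XY$ and our fixed character of $\A/k$. The product is the Tamagawa measure. The volume $\tau(G)$ of $[G]=G(k)\backslash G(\A)$ is $2$ for even $N$ and $1$ for odd $N$. For $v\notin S_0$,
\begin{equation}\label{vol}
e_R(1)=|R|^{a-1}\zeta_v(2)\cdots\zeta_v(2r-2)\times\begin{cases}L_v(r,\chi)&N\text{ even and }|R|=1,\\1&\text{otherwise.}\end{cases}
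\end{equation}
This is the usual point count unless $N$ is even and $|R|>1$. In that case $\wedge^2L_R$ has volume $|R|^{1-a}$ and $K_R$ maps onto $\SO_{2r-1}(\mathbf F_q)$. The Cayley transform identifies the kernel with a sublattice of $\wedge^2L_R$ of index $q^{\dim\SO_{2r-1}}$, which gives \eqref{vol}. At $v\in S_0$ above $p$ we still have $e_R(1)\ll|R|^{a-1}$, since $K_R\supseteq\exp(p^2\wedge^2L_R)$ for even $N$. Thus globally
\[
e_R(1)\ll|R|^{a-1},\qquad e^S_\chi(1)=w^S(\chi)\quad(S\supseteq S_0).
\]

\subsection{Arthur's classification}\label{arthur}
We recall what we need from \cite[\S\S1.4--1.5]{Ar2}. For odd $N$ we twist all parameters of $\Sp_{2n}$ by $\chi$, so that in both cases they have determinant $\chi$. For even $N$, representations are taken up to $\OO(V)$-conjugacy at each place.

The tempered dual of $G(k_v)$ is partitioned into packets $P_\phi$ of bounded size, indexed by the $\phi\in\Phi_v$ of determinant $\chi$. Packets are compatible with parabolic induction and stable under contragredients. With $\mu^{\rm pl}$ the Plancherel measure, define
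\begin{equation}\label{nu}
\int_{\Phi_v}F\,d\nu_v=\sum_{\chi}\int_{\widehat{G(k_v)}}\frac{F(\phi_\pi)}{|P_{\phi_\pi}|}\,d\mu^{\rm pl}(\pi).
\end{equation}

A parameter is \emph{almost tempered} if it has the form $\phi_0\oplus\bigoplus_i(\xi_i|\cdot|^{s_i}\oplus\xi_i^\vee|\cdot|^{-s_i})$ with $\phi_0,\xi_i$ tempered and $0<s_i<1/2$. Its packet consists of the corresponding induced representations. These have bounded length, and their restrictions to compact subgroups do not depend on the $s_i$.

The discrete spectrum of $[G]$ is a sum of spaces $L^2_\psi$ indexed by formal sums $\psi=\boxplus_i\Pi_i[b_i]$ of degree $N$.
\begin{enumerate}
\item[(A1)] If all $b_i=1$, the $\Pi_i$ are cuspidal of orthogonal type and each $\psi_v$ is almost tempered. The space $L^2_\psi$ is a sum of some of the products $\otimes\pi_v$ with $\pi_v\in P_{\psi_v}$, each with multiplicity at most $2$.
\item[(A2)] If $\psi=\Pi\in\cA_N$ and $\chi_\Pi=\chi$, every such product occurs with multiplicity $\tau(G)$. It is cuspidal, since by strong multiplicity one a residual representation cannot have cuspidal transfer.
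\item[(A3)] If some $b_i>1$, no constituent of $L^2_\psi$ is both unramified and tempered at a finite place. This follows from the constancy of the infinitesimal parameter in a local packet \cite{Mo}.
\end{enumerate}

\subsection{Some tools}\label{tools}
\emph{Arthur's multiplier theorem} \cite[Thm.~III.4.2]{Ar1}. Let $u$ be a bi-$K$-finite test function on a real reductive group. Let $\gamma$ be a compactly supported Weyl-invariant distribution on the real form of the Cartan subalgebra on which the roots are real. Then there is a test function $u_\gamma$ with $\pi(u_\gamma)=\widehat\gamma(\lambda)\pi(u)$ whenever $\pi$ has infinitesimal character $\lambda$. Here $\widehat\gamma(\lambda)=\int e^{\lambda(H)}\gamma(H)\,dH$. The support of $u_\gamma$ is bounded in terms of those of $u$ and $\gamma$.

\smallskip
\emph{Sauvageot's density principle} \cite{Sa}, with the proof completed in \cite{Ta}. Let $F$ be a bounded function of bounded support on the unitary dual of $G_S=\prod_{v\in S}G(k_v)$, whose restriction to the tempered dual is continuous $\mu^{\rm pl}$-almost everywhere. For every $\eps>0$ there are $f_1,f_2\in C_c^\infty(G_S)$ with $f_2(1)<\eps$ and $|F(\pi)-\tr\pi(f_1)|\leq\tr\pi(f_2)$ for all unitary $\pi$.

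\smallskip
\emph{Quadratic characters.} Let $S\supseteq S_0$. The number of $\chi$ with $\chi_S=\delta$ and $D^S_\chi\leq Z$ is asymptotic to $Z$ times the residue at $1$ of $2^{-|S|}\prod_{v\notin S}(1+q_v^{-s})$; see \cite{DW,Wo}. The Euler product in \eqref{w} converges uniformly in $\chi$. Enlarging $S$ and summing by parts therefore gives
\begin{equation}\label{sumw}
\sum_{\chi_S=\delta,\ D_\chi^S\leq Z}w^S(\chi)\sim\frac{\zeta_k^*Z^a}{2^{|S|}a}\prod_{v\in S,\,v\nmid\infty}(1-q_v^{-1})\prod_{v\notin S}(1-q_v^{-1})\mm_v^\circ,
\end{equation}
where $\mm_v^\circ=\frac12\sum_{\chi_v}e_{\chi_v}(1)q_v^{-ac(\chi_v)}=1+q_v^{-1}+O(q_v^{-2})$. Those $\chi$ that ramify at a given $v\notin S$ account for a proportion $O(1/q_v)$ of this sum. Also, there are $O(Z/H)$ orders with $|R|\leq Z$ and $\Nm\ff\geq H$, and $O(|R|^\eps)$ orders with a given discriminant.

\section{Local non-archimedean theory}\label{nonarch}
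In this section $F=k_v$ is non-archimedean, with residue cardinality $q$ and uniformizer $\varpi$.

\begin{proposition}\label{local}
Let $\phi$ be an almost tempered orthogonal parameter of dimension $N$ and determinant $\chi$. Put $m(\phi,R)=\sum_{\pi\in P_\phi}\tr\pi(e_R)$.
\begin{enumerate}
\item There is an order $R$ with $|R|=q^{c(\phi)}$, and for this order $m(\phi,R)\geq1$.
\item If $q$ is odd, $m(\phi,\fo_E)$ equals $1$ when $c(\phi)=c(\chi)$ and equals $0$ otherwise.
\end{enumerate}
\end{proposition}

Setting the exponents $s_i$ to zero changes neither $c(\phi)$ nor $m(\phi,R)$, so we assume that $\phi$ is tempered. For related newform theories, for unitary and odd orthogonal groups, see \cite{AOY,Ch}.

\subsection{The doubling integral at the least level}\label{doubling}
For an integral lattice $L$ in a quadratic space and an isometry $g$, put
\[
\|g\|_L=[L^*:\{x\in L^*:gx-x\in L\}].
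\]
This function is bi-$K(L)$-invariant, is invariant under inversion, and equals $1$ exactly on $K(L)$. The lattice $\bL(L)=\{(x,y)\in L^*\oplus L^*:x-y\in L\}$ is integral and self-dual in the doubled space $V\oplus(-V)$. If $\Delta$ is the diagonal, then
\begin{equation}\label{kernel}
\vol\big((g_1,g_2)\bL(L)\cap\Delta\big)=\vol(L^*)\,\|g_1^{-1}g_2\|_L^{-1}.
\end{equation}

Let $\pi$ be an irreducible tempered representation of $\OO(V)$. Define
\[
Z_L(s)=\int_{\OO(V)}\|g\|_L^{-(s+r-1)}\pi(g)\,dg\ \in\End(\pi^{K(L)}).
\]
On the Cartan cell of a dominant cocharacter $(t_i)$ we have $\|g\|_L\asymp q^{\sum|t_i|}$. The integral over this cell of the absolute value of a tempered coefficient is at most $q^{\sum(r-i)t_i}$ times a polynomial. So $Z_L(s)$ is a power series in $q^{-s}$ which converges for $\real s>0$. Its constant term is $\vol K(L)$.

Write $L_j=L_R$ for $R=\fo+\varpi^j\fo_E$. The groups $K(L_j)$ decrease with $j$. The integral lattices containing $L_j$ are exactly the $L_i$ with $i\leq j$. Indeed, $\HH^{r-1}$ splits off, and a lattice in $E$ which contains $1$ and has integral norms lies in $\fo_E$.

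The next proof passes to an orthogonal group in one more variable, an idea that we take from Murase and Sugano \cite{MS}.

\begin{lemma}\label{invertible}
Let $j$ be least with $\pi^{K(L_j)}\neq0$. Then $Z_{L_j}(s)$ is invertible for $\real s>0$.
\end{lemma}

\begin{proof}
Write $L=L_j=L_R$, and let $\sigma$ be the conjugation of $E$. The trace zero part of $\End_F(E)=E\oplus E\sigma$, with the form $-\det$, is the orthogonal sum of $E\sigma\simeq E$ and a line $Fu$. In $V^+=V\oplus Fu$ consider
\[
\Lambda=\HH^{r-1}\oplus\End_\fo(R)^{\tr=0}\simeq\HH^r\oplus\langle x^2\rangle .
\]
Then $\Lambda\cap V=L$. The group $K^+=\OO(\Lambda)$ acts on $\Lambda^*/\Lambda=\frac12\fo/\fo$ by scalars whose squares are $1$ modulo $4$. It therefore acts trivially, so $K^+=K(\Lambda)$. As $\Lambda^*$ projects onto $L^*$, it follows that $K^+\cap\OO(V)\subseteq K(L)$.

By the unramified doubling computation \cite{PR,MS}, the Satake transform of $\|\cdot\|_\Lambda^{-(s+r-1)}$ is
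\[
\frac{b(s)}{\prod_{i=1}^r(1-z_iq^{1/2-s})(1-z_i^{-1}q^{1/2-s})},\qquad b(s)=\prod_{i=0}^{r-1}(1-q^{-2s-2i}).
\]
The denominator is the transform of a compactly supported Hecke operator. So there are finitely many $g_i\in\OO(V^+)$ and polynomials $A_i$ with
\begin{equation}\label{inverse}
\sum_iA_i(q^{-s})\,\|xg_i\|_\Lambda^{-(s+r-1)}=b(s)1_{K^+}(x)\qquad(x\in\OO(V^+)).
\end{equation}

Suppose that $\xi\in\pi^{K(L)}$ and $Z_L(s)\xi=0$. We claim that for every $g\in\OO(V^+)$,
\begin{equation}\label{claim}
\int_{\OO(V)}\|h^{-1}g\|_\Lambda^{-(s+r-1)}\pi(h)\xi\,dh=0.
\end{equation}
Given this, \eqref{inverse} yields $b(s)\vol(K^+\cap\OO(V))\xi=0$, so $\xi=0$.

To prove the claim, put $\bL'=(1,g)\bL(\Lambda)$ and $e=(u,u)$. The vector $e$ is isotropic and $e^\perp/Fe=V\oplus(-V)$. The image $\bL''$ of $\bL'\cap e^\perp$ in this quotient is integral and self-dual. The diagonal of $V^+\oplus(-V^+)$ is $\Delta\oplus Fe$, and $(h,1)$ fixes $e$. Hence \eqref{kernel} gives
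\[
\|h^{-1}g\|_\Lambda^{-1}=c_g\vol\big((h,1)\bL''\cap\Delta\big)
\]
with $c_g>0$ independent of $h$. The lattice $\bL''\cap(V\oplus0)$ is integral and contains $L$. So it equals $L_i$ for some $i\leq j$, and $K(L_i)\times1$ preserves $\bL''$.

If $i<j$, then \eqref{claim} holds because $\pi^{K(L_i)}=0$. If $i=j$, then $L$ is a direct summand of each of the isometric self-dual lattices $\bL(L)$ and $\bL''$. By Witt's theorem over local rings \cite[\S4]{Kn}, the identity of $L$ extends to an isometry between them. Thus $\bL''=(1,h_0)\bL(L)$ for some $h_0\in\OO(V)$. By \eqref{kernel}, the integral \eqref{claim} is a multiple of $\pi(h_0)Z_L(s)\xi=0$.
\end{proof}

\begin{lemma}\label{least}
In the situation of Lemma \ref{invertible}, $c(\chi)+2j=c(\phi_\pi)$.
\end{lemma}

\begin{proof}
Put $L=L_j$ and $m=c(\chi)+2j$, so that $\vol(L^*)=q^{m/2}$ for the self-dual measure. For self-dual integral $\bL$, the functions $f_{s,\bL}(x)=\vol(x\bL\cap\Delta)^{s+r-1}$ are spherical vectors in the degenerate principal series of $\OO(V\oplus(-V))$. They are translates of one another. So the intertwining operator sends $f_{s,\bL}$ to $f_{1-s,\bL}$ times a scalar independent of $\bL$.

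By \eqref{kernel}, the local functional equation of Lapid and Rallis \cite{LR} now reads
\begin{equation}\label{FE}
Z_L(1-s)=\pm\kappa(s)\,q^{m(s-1/2)}\,\gamma(s,\phi_\pi)\,Z_L(s),
\end{equation}
where $\kappa$ is a rational function of $t=q^{-s}$ depending on neither $\pi$ nor $j$. We have used that the doubling $\gamma$-factor is that of the parameter; see \cite[\S\S4, 9]{CZ}.

Take determinants in \eqref{FE} and compare winding numbers along $|t|=q^{-1/2}$. By Lemma \ref{invertible}, $\det Z_L(s)$ has no zero or pole in $|t|<1$. The same is true of $L(s,\phi_\pi)$. These functions, and their reflections under $s\mapsto1-s$, therefore have winding number zero. Consequently $\gamma(s,\phi_\pi)$ has winding number $c(\phi_\pi)$, and $m-c(\phi_\pi)$ is the winding number of $\kappa$.

In particular $m-c(\phi_\pi)$ does not depend on $\pi$. The representation induced from the trivial character of a Borel subgroup has a constituent with a $K(L_0)$-fixed vector. Its parameter is $1^{2r-1}\oplus\chi$, so for this constituent $m-c(\phi_\pi)=0$.
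\end{proof}

\subsection{Proof of Proposition \ref{local} for even $N$}
The packet of $\OO(V)$ with parameter $\phi$ consists of the constituents of the representations induced from $P_\phi$ \cite{AG}. The group $K(L_R)$ contains the reflection in $1\in R$. So $m(\phi,R)$ is the total dimension of the $K(L_R)$-fixed vectors in this packet.

Let $\Lambda'=\HH^{r-1}\oplus\fo\subset L_j$, and let $V'$ be its span. An unramified tempered parameter of $\SO(V')$ has just one representation in its Vogan packet, the spherical one on the split form. By the local Gross--Prasad theorem \cite{Wa}, this representation is a quotient of some $\pi\in P_\phi$. Hence $\pi$ has a vector fixed by $\SO(\Lambda')$.

An element of $\bigcap_jK(L_j)$ preserves $\Lambda'=\bigcap_jL_j$ and fixes $V'^\perp\subset\bigcup_jL_j^*$. By compactness, our vector is fixed by $K(L_j)\cap\SO(V)$ for large $j$. Lemma \ref{least} now gives (1), and also the vanishing in (2).

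Finally let $q$ be odd and $c(\phi)=c(\chi)\leq1$. Then $\phi$ is the sum of a two-dimensional orthogonal parameter and $r-1$ dual pairs of unramified characters. So $P_\phi$ consists of constituents of one principal series, induced from a Borel subgroup $B$. The Iwasawa decomposition gives $G=B\cdot\SO(L_0)=BK_{\fo_E}$, because $\SO(L_0)=\pm K_{\fo_E}$. Thus $m(\phi,\fo_E)\leq1$.

\subsection{Proof of Proposition \ref{local} for odd $N$}
Let $(G_1,G_2)$ be $(\Sp_{2r-2},\OO(V))$ or $(\OO(V),\Sp_{2r})$, with Weil representation $\omega$. For irreducible tempered $\pi_1$, the coinvariants $\Theta(\pi_1)=(\pi_1\otimes\omega)_{G_1}$ are zero or irreducible and tempered \cite[Prop.~C.4]{GI}. With our twisting convention, the parameter of a non-zero $\Theta(\pi_1)$ is $\phi_{\pi_1}\oplus1$ \cite{AG}. Distinct $\pi_1$ have distinct non-zero lifts \cite{GT}. The integral $\int_{G_1}\langle g\xi,\xi'\rangle\,dg$ converges absolutely on $\pi_1\otimes\omega$ and defines a form on $\Theta(\pi_1)$.

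\emph{Part (1).} By the even case, there is a representation $\pi$ of $\OO(V)$ with parameter $\phi\oplus1$ whose least level $L=L_R$ has $|R|=q^{c(\phi)}$. Let $\varphi_x$ be the indicator function of $x\in(L^*/L)^r$. Then
\[
\sum_x\langle\omega^{(r)}(g)\varphi_x,\varphi_x\rangle=\vol(L^*)^r\|g\|_L^{-r}\qquad(g\in\OO(V)).
\]
Since $Z_L(1)\neq0$, the form above does not vanish on $\pi\otimes\rho_R^{(r)}$. So there is a non-zero $\Sp_{2r}(\fo)$-map $\rho_R^{(r)}\to\Theta(\pi)$.

The parameter of $\Theta(\pi)$ is $\phi\oplus1\oplus1$. Hence $\Theta(\pi)$ embeds in $\Ind(\chi\otimes\pi')$ for some $\pi'\in P_\phi$. Evaluation at the identity gives a non-zero $\Sp_{2n}(\fo)$-map $\rho_R^{(r)}\to\pi'$. The restriction of $\rho_R^{(r)}$ to $\Sp_{2n}(\fo)$ is a multiple of $\rho_R$. So the contragredient of $\pi'$ contributes to $m(\phi,R)$.

\emph{Part (2).} It suffices to show that $m(\phi,\fo_E)\leq m(\phi\oplus1,\fo_E)$. This follows if the form above is positive definite on $(\pi\otimes\rho_{\fo_E})^{\Sp_{2n}(\fo)}$ for each $\pi\in P_\phi$, since that space then injects into $\Theta(\pi)^{K(L_0)}$.

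As $q$ is odd, $\Lambda'$ is self-dual and splits off from $L_0$. Factor $\omega=\omega''\otimes\omega'$ on the metaplectic group, with $\omega'$ attached to $V'$. A vector in our space has the form $\xi\otimes\varphi$, where $\varphi$ is the indicator function of $\Lambda'^n$ and $\xi$ is a spherical vector of $\pi\otimes\omega''$.

The unitary representation $\pi\otimes\omega''$ is weakly contained in the regular representation. So $\langle g\xi,\xi\rangle$ is an integral of tempered spherical functions against a positive measure. The integral of the spherical function with Satake parameter $(z_i)$ against $\langle\omega'(g)\varphi,\varphi\rangle$ is an unramified doubling integral at the central point. By \cite[\S6]{Ga} it is a positive multiple of $\prod_i|1-z_iq^{-1/2}|^{-2}$. This proves positivity and completes the proof of Proposition \ref{local}.

\section{Local archimedean theory}\label{arch}
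In this section $v$ is infinite, $d=[k_v:\R]$, and $K$ is a maximal compact subgroup of $G=G(k_v)$. Let $\lambda(\pi)\in\C^n$ be the infinitesimal character of $\pi$, or its holomorphic half when $d=2$. We take it up to the group $W$ of signed permutations. For $\pi\in P_\phi$ with $\phi$ almost tempered,
\begin{equation}\label{archcond}
\fc_v(\phi)\asymp\prod_i(1+|\lambda_i(\pi)|)^{2d}.
\end{equation}

Let $\Sigma$ be the set of $\lambda(\pi)$ with $\pi$ tempered, and put $\beta(\lambda)=\prod_{\alpha>0}(1+|\langle\alpha,\lambda\rangle|)^d$. By Harish-Chandra's Plancherel formula, the $\pi$ with $\lambda(\pi)$ in the unit ball about $\lambda$ have measure $O(\beta(\lambda))$.

\subsection{Multiplicities of $K$-types}
For $x\in\R^n$, let $x^+$ be the decreasing rearrangement of the $|x_i|$, and let $\sigma_j(x)=x_1+\dots+x_j$. We identify a $K$-type $\tau$ with a highest weight, padded with a zero if $K$ has rank $n-1$.

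\begin{lemma}\label{Ktypes}
Let $\pi$ be irreducible and tempered, and put $\mu=d\,(\real\lambda(\pi))^+$. Then $\pi$ has a $K$-type with $\tau^+=\mu+O(1)$. Every $K$-type $\tau$ of $\pi$ satisfies
\[
\sigma_j(\mu)\leq\sigma_j(\tau^+)+O(1)\quad(1\leq j\leq n),\qquad[\pi:\tau]\ll(1+|\tau^+-\mu|)^{O(1)}.
\]
\end{lemma}

\begin{proof}
In suitable coordinates, $\mu$ is the Harish-Chandra parameter of the discrete series from which $\pi$ is induced. Let $\mathfrak l+\mathfrak u$ be the $\theta$-stable parabolic subalgebra that it defines. By \cite[\S\S6.5--6.6]{Vo}, $\pi$ is a constituent of a module cohomologically induced from a minimal principal series $I$ of the corresponding Levi subgroup. Its lowest $K$-types satisfy the first assertion. The Blattner formula \cite[Thm.~6.3.12]{Vo} and Kostant's theorem give
\[
[\pi:\tau]\ll\sum_y\sum_{m\geq0}\dim\Hom_{\mathfrak l\cap\mathfrak k}\big(E_y,S^m(\mathfrak u\cap\mathfrak p)\otimes I\big).
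\]
Here $E_y$ is irreducible of highest weight $y$, and $y$ takes $O(1)$ values, each with $y^+=\tau^++O(1)$.

Call $j$ a break if $\mu_j>\mu_{j+1}$, where $\mu_{n+1}=0$. At a break, the coweight $\sigma_j$ is central in $\mathfrak l$, acts on $I$ by $\sigma_j(\mu)+O(1)$, and is non-negative on $\mathfrak u$. A non-zero term therefore has
\[
\sigma_j(\mu)\leq\sigma_j(y)+O(1)\leq\sigma_j(\tau^+)+O(1).
\]
The outer inequality extends to all $j$. Indeed, $\sigma_j(\mu)$ is linear between breaks and constant after the last one, while $\sigma_j(\tau^+)$ is concave and non-decreasing.

Put $H=1+|\tau^+-\mu|$. At each break $\sigma_j(y)=\sigma_j(\mu)+O(H)$. The sum of these coweights is at least $1$ on $\mathfrak u$, so $m\ll H$. Let $j$ be the last break before $i$, or $0$ if there is none. From $\sigma_j(y)+|y_i|\leq\sigma_{j+1}(y^+)$ we get $|y_i|\leq\mu_i+O(H)$. Comparing the sums between consecutive breaks then gives $y=\mu+O(H)$. Since $\mu$ is orthogonal to the roots of $\mathfrak l$, we have $\dim E_y\ll H^{O(1)}$. The bound follows, because a type occurs in $I$ with multiplicity at most a constant times its dimension.
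\end{proof}

\subsection{Test functions}
\begin{proposition}\label{archtest}
Fix $C_0\geq1$. For each $\lambda_0\in\Sigma$ there are $O(1)$ functions $h\in C_c^\infty(G)$, supported in a compact set independent of $\lambda_0$, with the following properties.
\begin{enumerate}
\item $\|X*h\|_2^2\ll_X(1+|\lambda_0|)^{2\deg X}\beta(\lambda_0)$ for $X$ in the enveloping algebra.
\item $\sum_h\|\pi(h)\|_{\rm HS}^2\gg1$ for every unitary member $\pi$ of an almost tempered packet with $|\lambda(\pi)-\lambda_0|\leq C_0$.
\end{enumerate}
\end{proposition}

\begin{proof}
Assume that $\real\lambda_0=(\real\lambda_0)^+$. By Lemma \ref{Ktypes}, each $\pi$ in (2) contains one of the $O(1)$ types $\tau$ with $\tau^+=d\real\lambda_0+O(1)$. For each such $\tau$, project a sufficiently concentrated probability density to $\tau$ on both sides. This gives a test function $u$ such that $\pi(u)$ is a contraction of the $\tau$-isotypic space for all unitary $\pi$. We may arrange that it is within $1/2$ of the identity of that space for all $\pi$ in (2).

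Let $\gamma_0$ be a fixed smooth probability density on a small ball about $\varrho=(n,n-1,\dots,1)$. Put
\[
F(\lambda)=\int e^{\langle\lambda-\lambda_0,H\rangle}\gamma_0(H)\,dH,\qquad F_l(\lambda)=\sum_{w\in W}F(w\lambda)^l\quad(1\leq l\leq|W|).
\]
The multiplier theorem gives functions $h=h_{\tau,l}$ of bounded support with
\[
\pi(h)=(\dim\tau)^{-1/2}F_l(\lambda(\pi))\,\pi(u).
\]
If $|\lambda-\lambda_0|\leq C_0$ then $|F(\lambda)|\gg1$. By Newton's identities, $\max_l|F_l(\lambda)|\gg1$. This proves (2).

Now let $\pi$ be tempered and contain $\tau$. Let $\lambda$ be any representative of $\lambda(\pi)$, and put $y=\real(\lambda-\lambda_0)$. Lemma \ref{Ktypes} gives $\sigma_j(y)\leq O(1)$ for all $j$. Hence
\[
\langle y,\varrho\rangle=\sum_j\sigma_j(y)\leq-c|y|+O(1)
\]
with $c>0$. If the ball has radius less than $c$, integration by parts gives $F(\lambda)\ll_A(1+|\lambda-\lambda_0|)^{-A}$ for all $A$.

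On vectors of type $\tau$, the operator $\pi(X)$ has norm $\ll(1+|\lambda|+|\tau|)^{\deg X}$. So the Plancherel formula gives
\[
\|X*h\|_2^2\ll\int(1+|\lambda(\pi)|+|\lambda_0|)^{2\deg X}\,[\pi:\tau]\,|F_l(\lambda(\pi))|^2\,d\mu^{\rm pl}(\pi).
\]
Both $[\pi:\tau]$ and $\beta(\lambda(\pi))/\beta(\lambda_0)$ grow at most polynomially in the distance from $W\lambda(\pi)$ to $\lambda_0$. This proves (1).
\end{proof}

\begin{lemma}\label{cover}
There is a set of points $(\lambda_{0,v})\in\prod_{v\mid\infty}\Sigma_v$, all of size $O(Y)$, with
\[
\sum_{(\lambda_{0,v})}\prod_{v\mid\infty}\beta(\lambda_{0,v})\ll Y^{a-1+\eps},
\]
such that every almost tempered $(\phi_v)_{v\mid\infty}$ with $\prod_v\fc_v(\phi_v)\leq Y$ has infinitesimal character within $O(1)$ of one of them.
\end{lemma}

\begin{proof}
For $d=1$, the coordinates of a point of $\Sigma$ are real, or imaginary, or come in pairs that are conjugate up to sign. So for both values of $d$, the part of $\Sigma$ with $1+|\lambda_i|\asymp T_i$ is covered by $O(\prod T_i^d)$ unit balls. On it $\beta\ll\prod T_i^{(N-2)d}$. By \eqref{archcond}, each dyadic box contributes $O(Y^{(N-1)/2})$, and there are $O(Y^\eps)$ boxes.
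\end{proof}

\section{Global theory}\label{global}
Let $S$ be a finite set of places containing the infinite ones. Let $\cD$ be any set of orders with $|R|\leq Z$ whose completions at the places of $S$ are prescribed. At an infinite place the completion means $E_v$. Then $G_S$ does not depend on $R\in\cD$. Implied constants may depend on these local data.

Let $L$ be $L_R$ for even $N$, and the standard symplectic lattice for odd $N$. In both cases it has rank $2n$. To $x\in[G]$ attach the $\fo$-lattice
\[
L_x=x_\infty^{-1}(kL\cap x_f\widehat L)\subset k_\infty^{2n}.
\]
Let $\lambda_1\leq\dots\leq\lambda_{2n}$ be its successive minima over $k$. By reduction theory, $L_x$ contains with bounded index a lattice $\bigoplus\fo v_i$, where at each infinite place the $v_i$ are nearly orthogonal and $|v_i|\asymp\lambda_i$. Since $|R|L_x^*\subseteq L_x\subseteq L_x^*$,
\begin{equation}\label{transfer}
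1\ll\lambda_i\lambda_{2n+1-i}\ll Z.
\end{equation}

\subsection{The geometric estimate}\label{geom}
Fix a compact set $\Omega\subset G_S$ and put
\[
\mathcal N_R(x)=\sum_{1\neq\gamma\in G(k)}|(1_\Omega\otimes e^S_R)(x^{-1}\gamma x)|.
\]

\begin{proposition}\label{geometric}
For $0<\eta\leq1$,
\[
\sum_{R\in\cD}\int_{\lambda_1\geq\eta}\mathcal N_R(x)\,dx\ll Z^{N/2}(Z/\eta)^\eps,\qquad
\sum_{R\in\cD}e_R^S(1)\vol\{\lambda_1<\eta\}\ll Z^{a+\eps}\eta^{1/2}.
\]
\end{proposition}

\begin{proof}
If $\gamma$ contributes, then $g=x_\infty^{-1}\gamma x_\infty$ is bounded and $M(g-1)L_x^*\subseteq L_x$, for an integer $M$ depending on $\Omega$. In particular $g\neq1$ forces $\lambda_1\ll1$.

Divide these $g$ among $O(1)$ small balls. If $g,g_0$ lie in the same ball, then $y=g_0^{-1}g$ is close to $1$ and satisfies the same condition with $M^2$ in place of $M$. Near $1$, the map $y\mapsto y-y^{-1}$ is an injection into the Lie algebra. So it suffices to count bounded points in a fixed multiple of $\wedge^2L_x$ or $\mathrm{Sym}^2L_x$. The number of $\gamma$ is therefore
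\begin{equation}\label{count}
\ll\mathcal M(x)=\prod\max(1,(\lambda_i\lambda_j)^{-1})^{[k:\Q]},
\end{equation}
where the product is over $i<j$ for even $N$ and over $i\leq j$ for odd $N$.

\emph{Odd $N$.} Here $G$ and $L_x$ do not depend on $R$. On a Siegel set, $\mathcal M$ is comparable to the modular character of the Borel subgroup. Hence $\int_{\lambda_1\geq\eta}\mathcal M\ll\eta^{-\eps}$ and $\vol\{\lambda_1<\eta\}\ll\eta$. The second estimate follows.

For $g\neq1$, let $\mathfrak a$ be the smallest ideal with $M(g-1)L_x\subseteq\mathfrak aL_x$. If $\lambda_1\geq\eta$, its norm is $\ll\eta^{-O(1)}$. By \eqref{char},
\[
\sum_{R\in\cD}|e_R^S(x^{-1}\gamma x)|\ll\sum_{R\in\cD}|R|^{n-1/2}\Nm(\fd_R+\mathfrak a)^{1/2}\ll Z^{n+1/2}(Z/\eta)^\eps .
\]
As $n+1/2=N/2$, this proves the first estimate.

\emph{Even $N$.} We use averaging in the manner of Siegel \cite{Si} and Bhargava \cite{Bh}. Let $\mathcal X$ be the set of $\fo$-lattices in $k_\infty^N$ on which the fixed form $Q$ is integral. It is a countable union of $\OO(Q)$-orbits, and we give it the measure induced by Haar measure.

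The index of $K_R$ in $\SO(\widehat L_R)$ is $O(Z^\eps)$, because the orthogonal group of each local discriminant module has bounded order. Distinct orders give disjoint sets of orbits. So for any function $F\geq0$ of lattices,
\[
\sum_{R\in\cD}e^S_R(1)\int_{[G]}F(L_x)\,dx\ll Z^\eps\int_{\mathcal X}F .
\]
Let $\mathcal T$ be a small transversal to $\OO(Q)$ at $1$ in $\GL_N(k_\infty)$. The map $(t,L')\mapsto tL'$, from $\mathcal T\times\mathcal X$ to the space of all lattices, has Jacobian $\asymp1$. It changes successive minima by bounded factors. Through $t\mapsto Q\circ t^{-1}$, its fibre over a lattice injects into the set of bounded quadratic forms which are integral on that lattice.

Restrict now to a box $[k:\Q]\log\lambda_i=\ell_i+O(1)$, with $\ell_1\leq\dots\leq\ell_N$, which contains some $L_x$. By \eqref{transfer} and the value of the covolume, we may assume that
\[
\ell_i+\ell_{N+1-i}\geq0,\qquad\sum_i\ell_i\leq\tfrac12\log Z+O(1).
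\]
The set of all lattices in the box has measure $\ll\prod_{i<j}e^{-|\ell_i-\ell_j|}$. Each carries $\ll\prod_{i\leq j}\max(1,e^{\ell_i+\ell_j})$ bounded integral forms. So the integral of $\mathcal M$ over the part of $\mathcal X$ in the box is $\ll e^I$, where
\[
I=\sum_{i<j}\big(|\ell_i+\ell_j|-|\ell_i-\ell_j|\big)+2\sum_i\max(\ell_i,0).
\]

For $t>0$ put $u(t)=\#\{i:\ell_i>t\}-\#\{i:\ell_i<-t\}$. The identity $|x+y|-|x-y|=2\,\mathrm{sgn}(xy)\min(|x|,|y|)$ gives
\[
I=\int_0^\infty u(t)(u(t)+1)\,dt,\qquad\text{while}\qquad\sum_i\ell_i=\int_0^\infty u(t)\,dt.
\]
The inequalities $\ell_i+\ell_{N+1-i}\geq0$ give $u\geq0$. In both estimates only boxes with $\ell_1\leq O(1)$ occur. For these, $u(t)\leq N-1$ outside a bounded interval. Thus
\[
I\leq N\sum_i\ell_i+O(1)\leq\tfrac N2\log Z+O(1).
\]

There are $O((\log(2Z/\eta))^N)$ boxes with $\lambda_1\geq\eta$, which proves the first estimate. Also $\mathcal M\geq(\lambda_1\lambda_2)^{-1}\gg\lambda_1^{-1}Z^{-1/2}$ by \eqref{transfer}. So each box with $\lambda_1\ll1$ meets $\mathcal X$ in measure $\ll Z^a\lambda_1$. Summing over $\lambda_1<\eta$ proves the second.
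\end{proof}

\subsection{A trace inequality}\label{traceineq}
For $f\in C_c^\infty(G_S)$, let $J_R(f)$ be the trace of $f\otimes e_R^S$ on $L^2_{\rm cusp}([G])$.

\begin{proposition}\label{trace}
There is an integer $J=J(k,N)$ with the following property. Let $h\in C_c^\infty(G_S)$ have support in a fixed compact set, and be bi-invariant under a fixed compact open subgroup at the finite places. Let $T\geq1$, and suppose that $\|X*h\|_2\ll_XBT^{\deg X}$ for $\deg X\leq J$. Then
\[
\sum_{R\in\cD}J_R(h*h^*)\leq\tau(G)\|h\|_2^2\sum_{R\in\cD}e_R^S(1)+O\big(B^2Z^{N/2}(ZT)^\eps\big).
\]
If $h\otimes e_R^S$ annihilates the orthogonal complement of the cusp forms for every $R\in\cD$, then equality holds with the same error term.
\end{proposition}

\begin{proof}
We may assume that $Z$ is large. Let $\mathbf h$ be the operator given by $h\otimes(e_R^S)^{1/2}$. Let $\varphi$ run over an orthonormal basis of cusp forms, and put $\Psi(x)=(\mathbf h\varphi(x))_\varphi\in\ell^2$. Then $J_R(h*h^*)=\int_{[G]}\|\Psi\|^2$. If $\mathcal K$ is the automorphic kernel of $\mathbf h\mathbf h^*$, Bessel's inequality gives
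\begin{equation}\label{bessel}
\|\Psi(x)\|^2\leq\mathcal K(x,x)=\|h\|_2^2\big(e_R^S(1)+O(\mathcal N_R(x))\big).
\end{equation}
Put $\eta=(ZT)^{-4n}$. Proposition \ref{geometric} handles the region $\lambda_1\geq\eta$. Since $|\cD|\ll Z$, the upper bound follows once we show that $\|\Psi(x)\|\ll B$ for $\lambda_1<\eta$. This is a uniform version of the usual proof that cusp forms decay rapidly.

Since $\lambda_{n+1}\gg1$, some $j\leq n$ has $\lambda_j/\lambda_{j+1}\ll\lambda_1^{1/n}$. By \eqref{transfer}, $\lambda_j\lambda_{2n-j}\ll Z\lambda_1^{1/n}$, which is small. By integrality, $v_1,\dots,v_j$ span an isotropic subspace whose orthogonal complement is spanned by $v_1,\dots,v_{2n-j}$.

Let $U\subset G(k_\infty)$ be the unipotent radical of the stabilizer of this subspace. Its Lie algebra is spanned by the skew or symmetric products of $v_i$ and $v_l$ with $i\leq j$ and $l\leq2n-j$. Exponentiate the $\fo$-span of these products, multiplied by $M|R|$ for a suitable fixed even integer $M$. This gives a lattice $\Gamma\subset U$ such that $y\mapsto\Psi(xy)$ is left $\Gamma$-invariant. It has a fundamental domain $\mathcal F$ within $O(Z^2\lambda_1^{1/n})$ of the identity.

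By cuspidality $\int_{\mathcal F}\Psi(xuy)\,du=0$ for all $y\in G(k_\infty)$. Hence $\Psi(x)$ is the average over $(u_i)\in\mathcal F^J$ of the $J$th difference
\[
\sum_{I\subseteq\{1,\dots,J\}}(-1)^{|I|}\Psi\Big(x\prod_{i\in I}u_i\Big).
\]
Bound the derivatives of $\Psi$ by applying \eqref{bessel} to $X*h$ and using \eqref{count}. With $A$ independent of $J$, we obtain
\[
\|\Psi(x)\|\ll B\,(TZ^2\lambda_1^{1/n})^J(Z/\lambda_1)^A\ll B\lambda_1^{J/2n-2A}.
\]
This is $O(B)$ for large $J$.

Under the last hypothesis, $J_R(h*h^*)=\int_{[G]}\mathcal K(x,x)\,dx$ and the integrand is non-negative. Restrict to $\lambda_1\geq\eta$ and use both estimates of Proposition \ref{geometric} to obtain the lower bound.
\end{proof}

\subsection{The Plancherel law}\label{planch}
Now let $S\supseteq S_0$. Let $\cD(Z)$ be the set of $\chi$ with $\chi_S=\delta$ and $D_\chi^S\leq Z$, identified with the corresponding maximal orders.

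\begin{proposition}\label{plancherel}
Let $F$ be as in Sauvageot's principle. With $\pi$ running over $L^2_{\rm cusp}([G])$ with multiplicity,
\[
\sum_{\chi\in\cD(Z)}\Big|\sum_\pi F(\pi_S)\tr\pi^S(e_\chi^S)-\tau(G)\,w^S(\chi)\int F\,d\mu^{\rm pl}\Big|=o(Z^a).
\]
\end{proposition}

\begin{proof}
By Sauvageot's principle it suffices to treat $F(\pi)=\tr\pi(f)$. By the Dixmier--Malliavin theorem and polarization we may take $f=h*h^*$. Let $\Delta_\chi$ be the difference inside the absolute value. Proposition \ref{trace}, applied to the set where $\Delta_\chi>0$, shows that the positive terms sum to $o(Z^a)$. It remains to prove that $\liminf Z^{-a}\sum_\chi\Delta_\chi\geq0$.

We adapt the operators with cuspidal image of Lindenstrauss and Venkatesh \cite{LV}. The point is that one operator serves for all $\chi$, although the group and the level vary.

By Langlands' decomposition, the non-cuspidal spectrum is made of subquotients of representations induced from Levi subgroups $\GL_j\times G'$ with $j\geq1$. Let $\vartheta$ be the central character on the factor $\GL_j$, and suppose that $h\otimes e_\chi^S$ acts non-trivially.

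We claim that $\vartheta^2$ is unramified outside $S$. For even $N$, this follows from $G(k_v)=BK_{\fo_E}$ and $\GL_j(\fo_v)\subset K_{\fo_E}$. For odd $N$, $\rho_{\fo_E}$ is trivial or a Weil representation of $\Sp_{2n}(\mathbf F_q)$. In either case $\GL_j(\fo_v)$ acts by a quadratic character on its invariants under the unipotent radical, which gives the claim.

At $S$ the conductor of $\vartheta$ is bounded in terms of $h$. So the conductor of $\vartheta^2$ divides an integer $M$ independent of $\chi$. Choose a large rational prime $\ell\equiv1\pmod M$. Then
\begin{equation}\label{relation}
\prod_{v\mid\ell}\vartheta_v(\ell)^2\prod_{v\mid\infty}\vartheta_v(\ell)^2=1 .
\end{equation}

By positivity we may discard the $\chi$ that ramify above $\ell$, at a cost of $O(Z^a/\ell)$. Sort the others by their components above $\ell$. Let $z$ be the vector of all Satake parameters above $\ell$, and $\Lambda$ the vector of all coordinates of the infinitesimal character at infinity. Put
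\[
\Upsilon=\prod_{\mu\neq0}\prod_{\mu'}\big(1-z^{2\mu}\ell^{2\langle\mu',\Lambda\rangle}\big),
\]
where $\mu$ and $\mu'$ have entries in $\{0,\pm1\}$. By \eqref{relation}, $\Upsilon$ vanishes on the non-cuspidal representations above.

The function $\Upsilon$ is a finite sum of products of Satake transforms and Arthur multipliers. It is real on unitary representations. For each $\Lambda$ it is a non-zero Laurent polynomial in $z$, so it is non-zero almost everywhere for the Plancherel measure.

Let $u$ be a bi-$K$-finite test function on $G(k_\infty)$ which acts by contractions in unitary representations, with $u*h$ close to $h$ in $L^2$. Consider unitary representations that are spherical above $\ell$ and not annihilated by $u$. On these, $z$ and $\real\Lambda$ are bounded, say $|\Upsilon|\leq A$. For each $m$ there is a test function $h_m$, at $S$ and the places above $\ell$, which acts as
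\[
\big(1-(1-\Upsilon^2/A^2)^m\big)\,\pi\big((u*h)\otimes\textstyle\bigotimes_{v\mid\ell}e_{\chi_v}\big).
\]
The scalar lies in $[0,1]$, vanishes where $\Upsilon$ does, and tends to $1$ almost everywhere as $m\to\infty$.

Thus $J_\chi(h*h^*)\geq J_\chi(h_m*h_m^*)$, and the case of equality in Proposition \ref{trace} applies to $h_m$. By the Plancherel formula, $\|h_m\|_2^2\to\|u*h\|_2^2\prod_{v\mid\ell}e_{\chi_v}(1)$. Letting $Z\to\infty$, then $m\to\infty$, then $u*h\to h$, and finally $\ell\to\infty$ proves the lower bound.
\end{proof}

\section{Final counting}\label{final}

\subsection{Upper bounds}
By Proposition \ref{local}(1), the arithmetic conductor of $\Pi\in\cA_N$ is the discriminant $\fd_\chi\ff^2$ of an order $R(\Pi)$ belonging to $\chi=\chi_\Pi$. Write $\fc(\Pi)=\fc_\infty(\Pi)|R(\Pi)|$.

\begin{proposition}\label{upper}
Let $\cD$ be any set of orders with $|R|\leq Z$. Then
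\[
\#\{\Pi\in\cA_N:R(\Pi)\in\cD,\ \fc_\infty(\Pi)\leq Y\}\ll Y^{a-1+\eps}Z^{a-1}\big(|\cD|+Z^{1/2+\eps}\big).
\]
\end{proposition}

\begin{proof}
We may fix $\chi$ at the infinite places. For each point of Lemma \ref{cover}, form the tensor products $h$ of the functions of Proposition \ref{archtest}. By (A2) and Proposition \ref{local}(1), each $\Pi$ counted contributes $\gg1$ to $\sum_hJ_{R(\Pi)}(h*h^*)$. Apply Proposition \ref{trace} with $S$ the set of infinite places, $T=Y$ and $B^2=\prod_v\beta(\lambda_{0,v})$. Then sum using Lemma \ref{cover}.
\end{proof}

Sum over dyadic $Y$ with $Z\asymp X/Y$. This gives $O(X^a)$ representations of conductor at most $X$, and
\begin{equation}\label{tail}
\#\{\Pi:\fc(\Pi)\leq X,\ \max(\fc_\infty(\Pi),\Nm\ff)>H\}\ll X^aH^{-1/2}+X^{a-1/4}.
\end{equation}
For a fixed central character we have $|\cD|\ll Z^{1/2}$, and the same summation proves Corollary \ref{cor}(2).

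\subsection{Proof of Theorem \ref{MT2}}
We first record two estimates.

\smallskip
(i) \emph{The number of $\Pi\in\cA_N$ with $\chi_\Pi\in\cD(Z)$, with $\ff$ supported in $S$, and with $\phi_S$ non-tempered of bounded conductor is $o(Z^a)$.}

By (A2) and Proposition \ref{local}, each such $\Pi$ gives a cuspidal $\pi$ with $\tr\pi^S(e^S_\chi)\geq1$ and with $\pi_S$ non-tempered in a bounded set. Apply Proposition \ref{plancherel} to the non-tempered part of this set.

\smallskip
(ii) \emph{The number of sums $\Pi_1\boxplus\dots\boxplus\Pi_j$ of degree $N$, with $j\geq2$ summands of orthogonal type, bounded archimedean conductor, and arithmetic conductor of norm $O(Z)$, is $O(Z^{N/2+\eps})$.}

It suffices to have, in each degree $N'<N$, the bound $O(Z^{(N'+1)/2+\eps})$ for cuspidal representations. For $N'\geq3$ this is Proposition \ref{upper}, and for $N'=1$ it is clear. For $N'=2$, each representation is induced from a character of $\SO(E)$ trivial on $K_R$, where $\fd_R$ is its conductor. By the class number formula, $O(|R|^{1/2+\eps})$ of these characters are bounded at infinity.

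\smallskip
Now apply Proposition \ref{plancherel} to the function $F$ which equals $1_\cB(\phi_\pi)/|P_{\phi_\pi}|$ on the tempered dual and $0$ elsewhere. Its integral is $\nu_S(\cB)$. We separate the cuspidal spectrum according to $\psi$.

Suppose that some $b_i>1$. Fix a place $v\notin S$. By Proposition \ref{plancherel}, the $\chi$ ramified at $v$ contribute $O(Z^a/q_v)+o(Z^a)$ in all. For the other $\chi$, the component $\pi_v$ is unramified, hence non-tempered by (A3). So they contribute $o(Z^a)$, by Proposition \ref{plancherel} for $S\cup\{v\}$. Letting $q_v\to\infty$ shows that these $\psi$ contribute $o(Z^a)$.

Suppose that all $b_i=1$. By (A1) and Proposition \ref{local}(2), $\psi$ contributes $O(1)$. It contributes nothing unless $\psi_S$ has bounded conductor and $c(\psi_v)=c(\chi_v)$ outside $S$. By (i) and (ii), we may keep only those $\psi=\Pi\in\cA_N$ that are tempered at $S$.

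By (A2) and Proposition \ref{local}(2), such a $\Pi$ contributes exactly $\tau(G)$ if it is counted by $h(\chi,\cB)$, and $0$ otherwise. Dividing by $\tau(G)$ proves the theorem. \qed

\subsection{Proof of Theorem \ref{MT1} and Corollary \ref{cor}(1)}
Let $\cB\subset\Phi_S$ be a Jordan set. If $\ff$ is supported in $S$, then $\fc(\Pi)=\fc_S(\phi_S)D^S_\chi$, where $\fc_S=\prod_{v\in S}\fc_v$. Cut $\cB$ into Jordan sets on which the determinant is constant and $\fc_S$ is nearly constant. By Theorem \ref{MT2} and \eqref{sumw}, the number of such $\Pi$ with $\phi_S\in\cB$ and $\fc(\Pi)\leq X$ is $(C(S,\cB)+o(1))X^a$, where
\[
C(S,\cB)=\frac{\zeta_k^*}{2^{|S|}a}\int_\cB\fc_S^{-a}\,d\nu_S\prod_{v\in S,\,v\nmid\infty}(1-q_v^{-1})\prod_{v\notin S}(1-q_v^{-1})\mm_v^\circ .
\]

For $v\notin S_0$, the number $\mm_v^\circ$ is the part of the integral $\mm_v$ taken over the parameters with $c(\phi)=c(\det\phi)$. This follows from Proposition \ref{local}(2) and $e_\chi(1)=\int\tr\pi(e_\chi)\,d\mu^{\rm pl}$, because the Plancherel density is constant on almost all of these packets. Indeed, outside a null set each is a singleton, or is induced from a packet of $\SL_2$, which is a $\GL_2$-orbit. In particular $\mm_v\geq\mm_v^\circ$.

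The constants $C(S,\cB)$ are bounded, since the whole family has size $O(X^a)$. Letting $\cB$ and then $S$ increase shows that every $\mm_v$ is finite and that $\prod_{v\notin S_0}\mm_v/\mm_v^\circ$ converges. So the product defining $C$ converges absolutely, and $C=\sup C(S,\cB)>0$. This gives the lower bound in Theorem \ref{MT1}.

For the upper bound, fix $H$. Let $S$ contain all primes of norm at most $H$. Let $\cB$ contain every tempered $\phi_S$ compatible with $\max(\fc_\infty,\Nm\ff)\leq H$. By (i) and \eqref{tail}, the count above omits only $O(X^aH^{-1/2})+o(X^a)$ representations. Letting $H\to\infty$ proves Theorem \ref{MT1}. The same argument, keeping a given Jordan condition at a given finite set of places, proves Corollary \ref{cor}(1). \qed

\end{document}
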